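\documentclass{article}
\usepackage[left=3.18cm,right=3.18cm,top=2.54cm,bottom=2.54cm]{geometry}
\usepackage{indentfirst}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand\QQ{\mathbf{Q}}
\newcommand\RR{\mathbf{R}}
\newcommand\CC{\mathbf{C}}
\newcommand\ZZ{\mathbf{Z}}
\newcommand\GG{\mathbf{G}}
\newcommand\Qbar{\overline{\QQ}}
\newcommand\g{\mathfrak{g}}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Aut}{Aut}
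\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\divi}{div}

\begin{document}
\title{\textbf{Bounded cohomology classes of Lie groups made discrete}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every bounded cohomology class of degree two on a connected Lie group made discrete is continuous. For $\SL_n(\RR)$ and $\SL_n(\CC)$ in the stable range and in degree three, and for $\SU(2)$ in degree three, we prove that every bounded characteristic class of flat bundles is a limit of Galois conjugates of continuous bounded classes. In degree three this identifies the bounded characteristic classes with measures on the absolute Galois group of $\QQ$ and gives an exact formula for the Gromov seminorm. It follows that the rigidity conjecture for the Bloch group of $\CC$ holds modulo classes of seminorm zero.
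\end{abstract}

\section{Introduction}
This paper addresses the question of which characteristic classes of flat bundles are bounded. Let $G$ be a Lie group and $G^\delta$ its underlying discrete group. The real characteristic classes of flat $G$-bundles are the elements of $H^*(G^\delta;\RR)$. Such a class is \textbf{bounded} if it is represented by a bounded cocycle, or equivalently if it satisfies an inequality of Milnor--Wood type. Gromov \cite{Gr82} proved that the primary classes of real algebraic groups are bounded, and Dupont \cite{Du79} asked the same of all continuous classes of semisimple groups; see also \cite{Mo06}. We study the converse. The cohomology of $G^\delta$ contains a great many discontinuous classes \cite{Mi83}, and one would like to know which of them are bounded.

In degree two none is, and the answer holds already in bounded cohomology.

\begin{theorem}[Degree two]\label{thm:two}
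For every connected Lie group $G$, the map $H^2_{cb}(G;\RR)\to H^2_b(G^\delta;\RR)$ is an isomorphism. In particular $H^2_b(G^\delta;\RR)=0$ if $G$ is compact.
\end{theorem}

In higher degrees new bounded classes come from field automorphisms. We consider the following groups $G\subseteq \SL_n(\CC)$ and degrees $d\geq 1$:
\begin{enumerate}[(A)]
\item $G=\SL_n(\RR)$ or $\SL_n(\CC)$, with $d<n$ or $d=n=3$;
\item $G=\SL_2(\RR)$, $\SL_2(\CC)$ or $\SU(2)$, with $n=2$ and $d=3$.
\end{enumerate}
A finite list $\boldsymbol\sigma=(\sigma_1,\dots,\sigma_r)$ of automorphisms of the field $\CC$ defines a homomorphism
\[
\iota_{\boldsymbol\sigma}:G^\delta\to G\times \SL_n(\CC)^r,\qquad g\mapsto (g,\sigma_1g,\dots,\sigma_rg).
\]
Let $\mathcal C^d(G)\subseteq H^d(G^\delta;\RR)$ be the set of all classes $\iota_{\boldsymbol\sigma}^*c$, where $r$ and $\boldsymbol\sigma$ are arbitrary and $c$ is a \textit{continuous} bounded class of norm at most one on $G\times\SL_n(\CC)^r$. Our main result says that these classes account for everything.

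\begin{theorem}[Characterization]\label{thm:main}
In cases (A) and (B), the Gromov seminorm of every $\alpha\in H_d(G^\delta;\RR)$ is
\[
\|\alpha\|=\sup\{\langle x,\alpha\rangle : x\in\mathcal C^d(G)\}.
\]
A class in $H^d(G^\delta;\RR)$ is represented by a cocycle bounded by one if and only if it lies in the closure of $\mathcal C^d(G)$ for pointwise convergence on homology.
\end{theorem}

In degree three this can be made explicit. Let $\beta\in H^3_c(\SL_n(\CC);\RR)$ be the Borel class, normalized to restrict to the hyperbolic volume class on the standard $\SL_2(\CC)$. By Bucher, Burger and Iozzi \cite{BBI18}, it comes from a unique continuous bounded class, whose norm is
\[
b_n=\frac{n(n^2-1)}{6}\,v_3,
\]
where $v_3$ is the volume of the regular ideal tetrahedron. For $\sigma\in\Aut(\CC)$ put $\beta_\sigma(\alpha)=\langle\beta,\sigma_*\alpha\rangle$. We will see that this is a locally constant function of $\sigma|_{\Qbar}\in\Gal(\Qbar/\QQ)$. Call a function or a measure on $\Gal(\Qbar/\QQ)$ \textbf{admissible} if it is odd under left translation by complex conjugation and, unless $G=\SL_n(\CC)$, invariant under right translation by complex conjugation.

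\begin{theorem}[Degree three]\label{thm:three}
Let $G$ be $\SL_n(\RR)$ or $\SL_n(\CC)$ with $n\ge2$, or $\SU(2)$. Then
\[
\|\alpha\|=\frac1{b_n}\max_\sigma|\beta_\sigma(\alpha)|\qquad\text{for all }\alpha\in H_3(G^\delta;\RR).
\]
The bounded classes in $H^3(G^\delta;\RR)$ are exactly the classes $\int\beta_\sigma\,d\mu(\sigma)$, where $\mu$ is an admissible finite signed Borel measure on $\Gal(\Qbar/\QQ)$. The measure is unique, and the norm of the class is $b_n$ times its total variation.
\end{theorem}

Several special cases were within reach of earlier work. For many groups, Theorem \ref{thm:two} can be deduced from the computations of $H_2(G^\delta)$ in \cite{SW77,AD79,Sa86}; our proof is uniform and includes all exceptional groups. Over number fields, Monod \cite{Mo10} compared the bounded cohomology of $S$-arithmetic groups with continuous bounded cohomology, and his theorem is our arithmetic input. Neumann and Yang \cite{NY99} studied the Gromov seminorm on the Bloch group, where the volumes of Galois conjugates give a lower bound. Theorem \ref{thm:three} shows that this bound is always attained.

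The obstacle to passing from number fields to $\RR$ and $\CC$ is that the homology of $G^\delta$ is unknown. Whether every class in $H_3(\SL_2(\CC)^\delta;\QQ)$ is defined over $\Qbar$ is the content of the rigidity conjecture, see \cite{Sa89,Du01}. We get around this by proving that a deformation of a flat bundle changes its homology class only by a class of seminorm zero. In degree two we use Goldman's twist flows \cite{Go86}, in the spirit of Goldman and Xia \cite{GX11}. In higher degrees we start from Suslin's observation \cite{Su83} that specialization along an algebraic curve factors through a Jacobian. Suslin uses the divisibility of the Jacobian to treat finite coefficients. We use instead that each of its elements is a sum of boundedly many points of the curve, together with the fact that a bounded homomorphism into a normed space is zero.

The problem is not settled here in full generality. We do not treat unstable degrees above three, and from degree three on we determine the image of $H^d_b(G^\delta)\to H^d(G^\delta)$ but not its kernel. Nor do we prove the rigidity conjecture itself.

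\subsection*{Organization}
Section \ref{sec2} collects general facts on the Gromov seminorm. In Section \ref{sec3} we deform flat bundles over surfaces and prove Theorem \ref{thm:two}. Section \ref{sec4} prepares the tools from algebraic K-theory, and Section \ref{sec5} proves Theorem \ref{thm:main}. We finish in Section \ref{sec6} with Theorem \ref{thm:three} and its consequences for rigidity.

\section{Gromov seminorm for discrete groups}\label{sec2}
Coefficients are real unless indicated otherwise. For a discrete group $\Gamma$, the \textbf{Gromov seminorm} $\|\alpha\|$ of $\alpha\in H_d(\Gamma)$ is the infimum of the $\ell^1$-norms of the cycles representing $\alpha$ in the bar complex. Homomorphisms do not increase it. The norm of a cohomology class, bounded or ordinary, is the infimum of the supremum norms of its cocycles.

\begin{definition}
A homology class is \textbf{null} if its Gromov seminorm is zero.
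\end{definition}

Null classes form a vector subspace. If the seminorms of the multiples $m\alpha$, $m\in\ZZ$, are bounded, then $\alpha$ is null. The image of the fundamental class under a homomorphism $\ZZ^2\to\Gamma$ is null, since the torus has self-maps of every degree.

We use the following standard facts, for which we refer to \cite{Gr82,Mo01}. The first is an application of the Hahn--Banach theorem.

\begin{proposition}\label{prop:standard}
\begin{enumerate}[(i)]
\item For each $\alpha\in H_d(\Gamma)$ there is $c\in H^d_b(\Gamma)$ with $\|c\|\le1$ and $\langle c,\alpha\rangle=\|\alpha\|$. A class $x\in H^d(\Gamma)$ is represented by a cocycle bounded by one if and only if $|\langle x,\alpha\rangle|\le\|\alpha\|$ for all $\alpha$.
\item If $N$ is a closed amenable normal subgroup of a locally compact group $L$, then $H^*_{cb}(L/N)\to H^*_{cb}(L)$ is an isomorphism. This includes discrete groups.
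\item If $\Gamma$ is a lattice in a second countable locally compact group $L$, then $H^*_{cb}(L)\to H^*_b(\Gamma)$ is injective and isometric.
\end{enumerate}
\end{proposition}

The deeper result we need is due to Monod.

\begin{theorem}[\cite{Mo10}]\label{thm:monod}
Let $\Gamma$ be a lattice in a product $L=L_1\times\dots\times L_\ell$ of second countable locally compact groups. Assume that $\Gamma$ projects densely to every proper subproduct. Then $H^d_{cb}(L)\to H^d_b(\Gamma)$ is an isomorphism for $d<\ell$.\footnote{Monod's range is $d<2\ell$. For us any range that grows with $\ell$ will do.}
\end{theorem}

\section{Flat bundles over surfaces}\label{sec3}
Until the last subsection, $G$ is a non-trivial connected semisimple Lie group with trivial centre. We regard it as a group of automorphisms of its Lie algebra $\g$, so that it is Zariski dense in the adjoint group $G_\CC$. An element of $G_\CC$ is \textbf{regular} if its eigenvalue $1$ has multiplicity equal to the rank.

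For a closed connected oriented surface $\Sigma$ and $\rho:\pi_1\Sigma\to G$, write $[\rho]=\rho_*[\Sigma]\in H_2(G^\delta)$, and let $\g_\rho$ be the associated local system. A loop $\gamma$ and a vector $\xi\in\g$ fixed by $\rho(\gamma)$ define a class $\gamma\otimes\xi\in H_1(\Sigma;\g_\rho)$.

\subsection{Bending}
Let $\gamma$ be a simple closed curve and let $z\in G$ commute with $\rho(\gamma)$. Cutting the flat bundle along $\gamma$ and regluing by $z$ gives a new representation $\rho^z$. If $z=\exp(t\xi)$, the derivative of this deformation is, up to sign, the class in $H^1(\Sigma;\g_\rho)$ that is Poincar\'e dual to $\gamma\otimes\xi$; see \cite{Go86}.

\begin{lemma}\label{lem:bend}
The class $[\rho^z]-[\rho]$ is null.
\end{lemma}
\begin{proof}
Remove from $\Sigma\times[0,1]$ an open tubular neighbourhood of $\gamma\times\{1/2\}$. Cut the pulled back flat bundle along what remains of $\gamma\times[1/2,1]$, and reglue by $z$. This gives a flat bundle on a compact oriented $3$-manifold whose boundary components carry $\rho$, $\rho^z$ and a representation of the fundamental group of a torus.
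\end{proof}

\begin{lemma}\label{lem:span}
If $\rho$ has Zariski dense image, then $H_1(\Sigma;\g_\rho)$ is spanned by classes $\gamma\otimes\xi$ such that all non-zero powers of $\rho(\gamma)$ are regular.
\end{lemma}
\begin{proof}
The eigenvalues of the elements $\rho(\gamma)$ have bounded degree over a fixed finitely generated field. Hence there is $m\geq1$ such that those which are roots of unity have order dividing $m$. If $\rho(\gamma)^m$ is regular, so are all non-zero powers of $\rho(\gamma)$.

The Killing form identifies the dual of $H_1(\Sigma;\g_\rho)$ with $H^1(\Sigma;\g_\rho)$. Let $u:\pi_1\Sigma\to\g$ be a cocycle annihilating all the classes in the statement. Whenever $\rho(\gamma)^m$ is regular we then have
\[
u(\gamma)\in\ker(\rho(\gamma)-1)^\perp=\im(\rho(\gamma)-1).
\]
We must show that $u$ is a coboundary.

Let $L\subseteq\g_\CC\rtimes G_\CC$ be the Zariski closure of the group of pairs $(u(\gamma),\rho(\gamma))$. It maps onto $G_\CC$, so $\mathfrak a=L\cap\g_\CC$ is an ideal and $L$ is connected. The set of $(v,g)\in L$ with $v\in\im(g-1)$ is constructible and Zariski dense. It therefore contains a non-empty open subset of $L$, and hence a non-empty open subset of some fibre $(v+\mathfrak a,g)$. Thus $\mathfrak a\subseteq\im(g-1)$. Since $\mathfrak a$ has a $g$-invariant complement, $g-1$ is invertible on $\mathfrak a$. But an inner automorphism of a non-zero semisimple Lie algebra has a non-zero fixed vector, so $\mathfrak a=0$.

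Consequently $L$ is semisimple, and its affine action on $\g_\CC$ has a fixed point. So $u$ is a coboundary over $\CC$, and hence over $\RR$.
\end{proof}

\subsection{Deformations}
\begin{proposition}\label{prop:local}
If $\rho$ has Zariski dense image, then $[\rho']-[\rho]$ is null for all $\rho'$ sufficiently close to $\rho$ in $\Hom(\pi_1\Sigma,G)$.
\end{proposition}
\begin{proof}
The genus of $\Sigma$ is at least two. By Lemma \ref{lem:span}, choose loops $\gamma_1,\dots,\gamma_k$ such that all non-zero powers of each $\rho(\gamma_i)$ are regular and the classes $\gamma_i\otimes\xi$ span $H_1(\Sigma;\g_\rho)$. By Scott's theorem \cite{Sc78}, each $\gamma_i$ lifts, up to homotopy, to a simple closed curve in some finite cover. Let $p:\Sigma'\to\Sigma$ be a finite normal cover dominating these covers. Every component $\gamma'$ of the pull-back of any $\gamma_i$ is then homotopic to a simple closed curve, and $p^*\rho(\gamma')$ is regular.

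Both $\rho$ and $p^*\rho$ are Zariski dense, so they have no non-zero invariant vector in $\g$. Near such a point the representation space is a manifold whose tangent spaces are the spaces of cocycles, and the dimension of $H^1$ is constant \cite{Go84}. Near a regular element, the spaces $\ker(g-1)$ form a smooth vector bundle.

On a neighbourhood $W$ of $p^*\rho$ we thus obtain finitely many smooth vector fields $V_j$. They are the fields given by conjugation along a basis of $\g$, and the fields given by bending along each curve $\gamma'$ in the directions of a local frame of $\ker(g-1)$, evaluated at the holonomy $g$ of $\gamma'$. By Lemma \ref{lem:bend}, the homology class of a representation is constant modulo null classes along the flow of each $V_j$.

Let $\rho_t$ be a smooth path in a small neighbourhood of $\rho$. The classes $\gamma_i\otimes\xi$ continue to span, so the Poincar\'e dual of the velocity of $\rho_t$ can be written as $\sum_i\gamma_i\otimes\xi_i(t)$, with $\xi_i(t)$ smooth and fixed by $\rho_t(\gamma_i)$. Pull-back in cohomology is dual to transfer in homology. The transfer of $\gamma_i\otimes\xi_i(t)$ is the sum of the curves $\gamma'$ over $\gamma_i$, each carrying the pulled back section. Since coboundaries are the velocities of conjugations, we get
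\[
\frac{d}{dt}p^*\rho_t=\sum_j a_j(t)\,V_j(p^*\rho_t)
\]
with smooth functions $a_j$.

By the orbit theorem \cite{Sn73}, the orbits of the family $\{V_j\}$ in $W$ are immersed submanifolds to which every $V_j$ is tangent. Uniqueness for the above differential equation shows that $p^*\rho_t$ stays in one orbit. Therefore $[p^*\rho_t]=\deg(p)[\rho_t]$ is constant modulo null classes. Every $\rho'$ near $\rho$ is the endpoint of such a path.
\end{proof}

Let $\widetilde G$ be the universal cover of $G$, and let $o:H_2(G^\delta;\ZZ)\to\pi_1G$ be the homomorphism defined by this central extension. Choose $c_1,\dots,c_h\in\widetilde G$ generating a subgroup with Zariski dense image. The map
\[
\mu:\widetilde G^{2h}\to\widetilde G,\qquad (x_1,y_1,\dots,x_h,y_h)\mapsto\prod_j[x_j,y_j]
\]
sends $q=(c_1,1,\dots,c_h,1)$ to $1$. It is a submersion at $q$, because $\sum_j\im(c_j-1)=\g$.

\begin{proposition}\label{prop:kernel}
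Every class in the kernel of $o$ is null.
\end{proposition}
\begin{proof}
Such a class is represented by a surface, with generators mapped to elements $a_i,b_i\in\widetilde G$ satisfying $\prod[a_i,b_i]=1$. Choose paths $a_i(t),b_i(t)$ from $1$ to $a_i,b_i$. Then $w(t)=\prod[a_i(t),b_i(t)]$ is a loop based at $1$.

The based loop group of $\widetilde G$ is connected, so $w^{-1}$ is a pointwise product $w_1\cdots w_s$ of arbitrarily small based loops. Using a local section of $\mu$ through $q$, write $w_j=\mu(q_j)$, where $q_j$ is a loop based at $q$. The concatenated tuple
\[
\big((a_i(t),b_i(t))_i,\ q_1(t),\dots,q_s(t),\ q\big)
\]
defines a continuous path $\rho_t$ of representations of a fixed surface group in $G$. All of them are Zariski dense, thanks to the last block.

The tuple $q$ and the tuples $(1,1)$ define representations that factor through free groups, so they contribute nothing to homology. Hence $[\rho_0]=0$ and $[\rho_1]$ is the given class. Now apply Proposition \ref{prop:local} along the path.
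\end{proof}

\subsection{The proof of Theorem \ref{thm:two}}
Let $G$ be any connected Lie group. The preimage of the centre of $G/\mathrm{Rad}(G)$ is a closed solvable normal subgroup, so it is amenable both as a topological group and as a discrete group. By Proposition \ref{prop:standard}(ii) we may assume that $G$ is semisimple with trivial centre. Then $G$ contains a lattice, and injectivity follows from Proposition \ref{prop:standard}(iii).

Let $c\in H^2_b(G^\delta)$. By Proposition \ref{prop:kernel}, its evaluation on $H_2(G^\delta;\ZZ)$ has the form $\chi\circ o$ for some homomorphism $\chi:\pi_1G\to\RR$. The class $\chi\circ o$ is a combination of the K\"ahler classes of the Hermitian factors of $G$, and so it comes from $H^2_{cb}(G)$; see \cite{BIW10}. After subtracting it, $c$ is the coboundary of a homogeneous quasimorphism $\varphi$ on $G^\delta$.

It remains to see that $\varphi=0$. Elements near $1$ are products of $h$ commutators, so $\varphi$ is bounded near $1$ and hence on compact sets. Write $G=KAK$, with $K$ maximal compact and $A$ a maximal split abelian subgroup. By homogeneity $\varphi$ vanishes on $K$. On $A$ it is a homomorphism invariant under the Weyl group, so it vanishes there too. Thus $\varphi$ is bounded and homogeneous, which means $\varphi=0$. \qed

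\section{Technical preparations}\label{sec4}
From now on $G$ is as in case (A) or (B). We write $G=\GG(F)$, where $F$ is $\RR$ or $\CC$, and $\GG$ is either $\SL_n$ or the norm one group of the rational Hamilton quaternions. Put $G_{\mathrm{alg}}=\GG(F\cap\Qbar)$. By a \textbf{curve} we mean a smooth, geometrically connected affine curve $U$ over $F$. Its smooth completion is denoted by $\overline U$.

\subsection{Joining points by curves}
\begin{lemma}\label{lem:join}
Let $V$ be an affine scheme of finite type over $\QQ$. Every connected component of $V(F)$ contains a point of $V(F\cap\Qbar)$. Any two points of a component are joined by a finite chain in which consecutive points are the images, under a morphism $U\to V_F$ from a curve, of two points in one connected component of $U(F)$.
\end{lemma}
\begin{proof}
For $F=\CC$, the irreducible components of $V_\CC$ are defined over $\Qbar$. Any two points of an irreducible variety lie on an irreducible one-dimensional subvariety, which we normalize.

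For $F=\RR$, the components are semialgebraic sets defined over $\RR\cap\Qbar$, so they contain algebraic points, and they are connected by semialgebraic paths \cite{BCR98}. Subdivide such a path so that each non-constant piece lies in an irreducible one-dimensional closed subvariety and, apart from its endpoints, avoids the singular locus. Each piece lifts to the normalization, endpoints included, since normalization is a finite morphism. The normalization has a real point, so it is geometrically connected.
\end{proof}

\subsection{Stable homology}
For a commutative ring $A$, the block sum of matrices makes $H_*(\GL(A);\QQ)$ the free graded commutative algebra on $\bigoplus_{j\ge1}K_j(A)_\QQ$, embedded by the Hurewicz map. For $j\ge2$, the classes of $K_j(A)$ come from the homology of the elementary group $E(A)$. If $A$ is a field, $H_*(\SL(A);\QQ)$ is the subalgebra generated by the $K_j(A)_\QQ$ with $j\geq2$. See \cite{We13} for these and the other basic properties of K-theory used below.

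We need two comparisons with unstable homology. Here $K_3^{\mathrm{ind}}$ is the quotient of $K_3$ by the products of three units.

\begin{theorem}\label{thm:stab}
\begin{enumerate}[(i)]
\item \cite{HT10} Let $k$ be a field of characteristic zero. If $d<n$ or $d=n=3$, then $H_d(\SL_n(k);\ZZ)\to H_d(\SL_M(k);\ZZ)$ is an isomorphism for all $M\ge n$.
\item \cite{PS83,DPS88,Sa89} For $G=\SL_2(\RR)$, $\SL_2(\CC)$ or $\SU(2)$, the composite
\[
H_3(G^\delta;\QQ)\to H_3(\SL(\CC)^\delta;\QQ)=K_3(\CC)_\QQ\to K_3^{\mathrm{ind}}(\CC)_\QQ
\]
is injective.
\end{enumerate}
\end{theorem}

In case (A) we identify $H_d(G^\delta)$ with $H_d(\SL(F)^\delta)$. The seminorm always refers to the fixed group $G=\SL_n(F)$.

\begin{lemma}\label{lem:uniform}
Assume case (A). Let $\pi$ be a finitely generated group, $\gamma\in H_d(\pi;\QQ)$ and $M\ge n$. Then $\|\tau_*\gamma\|$ is bounded as $\tau$ ranges over $\Hom(\pi,\SL_M(F))$.
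\end{lemma}
\begin{proof}
The scheme $\Hom(\pi,\SL_M)_F$ is affine of finite type. By Noetherian induction, it suffices to find a bound on a non-empty open subset of each integral closed subscheme $\Spec B$.

Let $k$ be the fraction field of $B$, let $\tau_B$ be the tautological representation, and let $z$ be a cycle representing $\gamma$. By Theorem \ref{thm:stab}(i),
\[
\tau_B(z)=z'+\partial w,
\]
where $z'$ is a cycle of $\SL_n(k)$ and $w$ is a chain of $\SL_M(k)$. The finitely many matrices involved have entries in some $B[1/b]$. The equation can therefore be specialized at every $F$-point $\tau$ with $b(\tau)\neq0$, and there $\|\tau_*\gamma\|$ is at most the $\ell^1$-norm of $z'$.
\end{proof}

\subsection{Specialization along a curve}
Let $U=\Spec A$ be a curve and $x\in K_j(A)$. For an effective divisor $D$ on $U$ with coordinate ring $A_D$, let $x(D)\in K_j(F)$ be the image of $x$ under the exact functor $M\mapsto M\otimes_AA_D$ from projective $A$-modules to $F$-vector spaces. By the additivity theorem, $x(D)$ is additive in $D$, so it extends to all divisors. The next lemma is a form of Suslin's argument in \cite{Su83}.

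\begin{lemma}\label{lem:RR}
Let $P,Q\in U(F)$. There is an integer $N$ such that for every $m\in\ZZ$ there is an effective divisor $D_m$ of degree $N$ on $U$ with
\[
m\big(x(P)-x(Q)\big)=x(D_m)-Nx(Q).
\]
\end{lemma}
\begin{proof}
Let $Z=\overline U\setminus U$, with its reduced structure. First suppose that $f$ is a rational function with $f|_Z=1$. We claim that $x(\divi f)=0$. We may assume that $f$ is not constant. Then $f^{-1}(\mathbf P^1\setminus\{1\})$ is contained in $U$, and it is finite and flat over $\mathbf P^1\setminus\{1\}\cong\mathbf A^1$. The transfer of $x$ lies in $K_j(\mathbf A^1_F)=K_j(F)$, so its values at the two points $0,\infty$ agree. These values are $x(f^*0)$ and $x(f^*\infty)$, which proves the claim.

Now let $g$ be the genus of $\overline U$, and put $N=2g+\deg Z$ and $D=m(P-Q)+NQ$. The divisor $D-Z$ has degree $2g$, so $H^1(\overline U,\mathcal O(D-Z))=0$. Hence there is $f\in H^0(\overline U,\mathcal O(D))$ with $f|_Z=1$. The divisor $D_m=D+\divi f$ is effective of degree $N$ and is supported in $U$. By the claim, $x(D_m)=x(D)$.
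\end{proof}

In degree three the points at infinity can be ignored.

\begin{lemma}\label{lem:recip}
Let $F=\CC$ and $x\in K_3(A)$. If $D$ is a divisor on $U$ that is principal on $\overline U$, then $x(D)=0$ in $K_3^{\mathrm{ind}}(\CC)$.
\end{lemma}
\begin{proof}
Write $D=\divi f$. Weil reciprocity in K-theory gives $\sum_{P\in\overline U}\partial_P(\{f\}\cdot x)=0$ in $K_3(\CC)$. For $P\in U$ the summand is $\ord_P(f)\,x(P)$, up to a universal sign. For $P\notin U$ the function $f$ is a unit at $P$, and the summand is $\pm\{f(P)\}\cdot\partial_Px$. This lies in $K_1(\CC)\cdot K_2(\CC)$, which vanishes in $K_3^{\mathrm{ind}}(\CC)$ because $K_2(\CC)$ is generated by symbols.
\end{proof}

\section{Characterization of bounded classes}\label{sec5}
We first reduce to matrices with algebraic entries, and then treat those by arithmetic.

\subsection{Deformations are null}
\begin{proposition}\label{prop:deform}
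Assume case (A) or (B). Let $\pi$ be a finitely generated group and $\alpha\in H_d(\pi)$. If $\rho$ and $\rho'$ lie in the same connected component of $\Hom(\pi,G)$, then $\rho_*\alpha-\rho'_*\alpha$ is null.
\end{proposition}
\begin{proof}
We may assume that $\alpha$ is rational. By Lemma \ref{lem:join} applied to $\Hom(\pi,\GG)$, it suffices to consider a curve $U=\Spec A$, a homomorphism $\varrho:\pi\to\GG(A)$, and two points $P,Q$ in one connected component $I$ of $U(F)$. For $R\in U(F)$, let $\alpha_R\in H_d(G^\delta;\QQ)$ be the specialization of $\varrho_*\alpha$ at $R$. We must show that $\alpha_P-\alpha_Q$ is null.

\smallskip
\textit{Case (A).} The image of $\varrho_*\alpha$ in $H_d(\GL(A);\QQ)$ is a polynomial in finitely many classes $x_i\in K_{j_i}(A)$, and $\alpha_R$ is the same polynomial in the $x_i(R)$. Since $\alpha_R$ lies in $H_*(\SL(F)^\delta;\QQ)$, we may apply the retraction onto this subalgebra that kills $K_1(F)$, and so discard the $x_i$ of degree one. Hence $\alpha_P-\alpha_Q$ is a finite sum of terms
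\[
\big(x(P)-x(Q)\big)\cdot y,\qquad x\in K_j(A),\quad j\ge2,\quad y\in H_{d-j}(\SL(F)^\delta;\QQ).
\]

Fix such a term. Write the Hurewicz image of $x$ as $\tau_*\gamma$, where $\tau:\pi'\to E_r(A)$ is defined on a finitely generated group. Likewise write $y=\tau'_*\gamma'$ with $\tau':\pi''\to\SL_s(F)$ and $\pi''$ finitely generated. Take $N$ and $D_m$ from Lemma \ref{lem:RR}. The action of $\pi'$ on $A_{D_m}^r$ is a representation $\tau_m:\pi'\to\SL_{rN}(F)$; its determinant is one because elementary matrices act unipotently. Therefore
\[
m\big(x(P)-x(Q)\big)\cdot y=(\tau_m\oplus\tau')_*(\gamma\times\gamma')-Nx(Q)\cdot y .
\]
The group $\pi'\times\pi''$, the class $\gamma\times\gamma'$ and the rank $rN+s$ do not depend on $m$. By Lemma \ref{lem:uniform} the right side has bounded seminorm, so our term is null.

\smallskip
\textit{Case (B).} Put $A_\CC=A\otimes_F\CC$, and view $\varrho$ as a representation in $\SL_2(A_\CC)$. Let $x\in K_3(A_\CC)_\QQ$ be the linear term of $\varrho_*\alpha$ in the free algebra $H_*(\GL(A_\CC);\QQ)$. The image of $\alpha_R$ in $K_3(\CC)_\QQ$ is $x(R)$. By Lemma \ref{lem:recip} and Theorem \ref{thm:stab}(ii),
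\begin{equation}\label{eq:relation}
\sum n_R\,\alpha_R=0\quad\text{whenever $\sum n_RR$ is supported in $U(F)$ and principal on $\overline U_\CC$.}
\end{equation}

Let $J$ be the Jacobian of $\overline U$ and $g$ its dimension. The identity component $J(F)^0$ is a compact connected Lie group. The map $\overline U^g\to J$ sending $(R_i)$ to $\sum(R_i-Q)$ is generically \'etale, and $I^g$ is Zariski dense in its source. So the image of $I^g$ has non-empty interior in $J(F)^0$. By compactness there is an integer $N$ such that every element of $J(F)^0$ is a sum of $N$ differences of points of $I$. Applying this to $m(P-Q)$ and using \eqref{eq:relation}, we obtain
\[
m(\alpha_P-\alpha_Q)=\sum_{i=1}^N(\alpha_{P_i}-\alpha_{Q_i})
\]
for some $P_i,Q_i\in I$. The right side has seminorm at most $2N\|\alpha\|$, independently of $m$.
\end{proof}

\begin{corollary}\label{cor:alg}
Every class in $H_d(G^\delta)$ is the sum of a class coming from $H_d(G_{\mathrm{alg}})$ and a null class.
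\end{corollary}
\begin{proof}
The class comes from a finitely generated subgroup $\pi\subset G$. By Lemma \ref{lem:join}, the inclusion of $\pi$ lies in the same component of $\Hom(\pi,G)$ as a representation in $G_{\mathrm{alg}}$.
\end{proof}

\subsection{Algebraic classes}
\begin{proposition}\label{prop:arith}
If $\alpha\in H_d(G^\delta)$ comes from $H_d(G_{\mathrm{alg}})$, there is $x\in\mathcal C^d(G)$ with $\langle x,\alpha\rangle\ge\|\alpha\|$.
\end{proposition}
\begin{proof}
The class comes from $\GG(\mathcal O_k[1/m])$ for some number field $k\subset F$ and some integer $m$. We may assume that $m$ is divisible by more than $d$ odd primes. If $F=\CC$, put $k'=k(i)$. If $F=\RR$, put $k'=k(\sqrt a)\subset\RR$, where $a\in k$ is positive in the given embedding and negative in all other real embeddings of $k$. In both cases, any real place of $k'$ restricts to the given embedding of $k$.

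The group $\Gamma=\GG(\mathcal O_{k'}[1/m])$ is a lattice in $L=L_\infty\times L_f$, where
\[
L_\infty=\prod_{v\mid\infty}\GG(k'_v),\qquad L_f=\prod_{v\mid m}\GG(k'_v).
\]
The factors over odd primes are not compact, so we can group the factors of $L$ into more than $d$ non-compact blocks. By strong approximation \cite{PR94}, $\Gamma$ projects densely to every proper subproduct of these blocks.

Let $\alpha'\in H_d(\Gamma)$ be the class through which $\alpha$ factors. By Theorem \ref{thm:monod} and Proposition \ref{prop:standard}(i), (iii), there is $c\in H^d_{cb}(L)$ with
\[
\|c\|\le1,\qquad\langle c,\alpha'\rangle=\|\alpha'\|\ge\|\alpha\|.
\]
Let $c_\infty$ be the restriction of $c$ to $L_\infty$. Semisimple $p$-adic groups have no continuous cohomology with trivial real coefficients in positive degrees, and $H^*_c(L_\infty)\to H^*_c(L)$ is an isomorphism \cite{BW00}. Hence $c$ and the pull-back of $c_\infty$ agree in $H^d_c(L)$, and they take the same value on $\alpha'$.

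Finally, every complex embedding of a number field in $\CC$ extends to an automorphism of $\CC$. By our choice of $k'$, the map $\GG(k)\to L_\infty$ is therefore the composite of some $\iota_{\boldsymbol\sigma}$ with a continuous homomorphism $G\times\SL_n(\CC)^r\to L_\infty$. The latter sends $G$ diagonally to the real factors, if there are any, and identifies the copies of $\SL_n(\CC)$ with the complex factors. Pulling back $c_\infty$ gives the required class $x$.
\end{proof}

\subsection{The proof of Theorem \ref{thm:main}}
Each $x\in\mathcal C^d(G)$ satisfies $|\langle x,\alpha\rangle|\le\|\alpha\|$ for all $\alpha$, and in particular vanishes on null classes. So both sides of the asserted formula are unchanged when a null class is added to $\alpha$. The formula now follows from Corollary \ref{cor:alg} and Proposition \ref{prop:arith}.

The set $\mathcal C^d(G)$ is symmetric. It is also convex, as one sees by concatenating lists of automorphisms. By the bipolar theorem and the formula, its closure consists of the classes $x$ with $|\langle x,\alpha\rangle|\le\|\alpha\|$ for all $\alpha$. Proposition \ref{prop:standard}(i) finishes the proof. \qed

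\section{Rigidity in degree three}\label{sec6}
By the van Est isomorphism, the groups $\SL_n(\RR)$, $\SL_n(\CC)$ and $\SU(2)$ all have $H^1_c=0$. Their $H^3_c$ vanishes, except for $\SL_n(\CC)$, where it is spanned by $\beta$. So $H^3_c$ of a finite product of such groups has a basis consisting of the Borel classes of the complex factors. Complex conjugation $\kappa$ sends $\beta$ to $-\beta$.

We also use the theorem of Borel and Yang \cite{BY94} that
\begin{equation}\label{eq:BY}
H^*_c(\GG(k\otimes_\QQ\RR))\xrightarrow{\ \cong\ }H^*(\GG(k))
\end{equation}
for every number field $k$.

\begin{proof}[Proof of Theorem \ref{thm:three}]
We have $|\beta_\sigma(\alpha)|\le b_n\|\alpha\|$. So by Corollary \ref{cor:alg}, for fixed $\alpha$ the number $\beta_\sigma(\alpha)$ depends only on the restriction of $\sigma$ to some number field. It thus defines a locally constant function on $\Gal(\Qbar/\QQ)$. This function is admissible, because $\kappa^*\beta=-\beta$, while $\kappa$ acts trivially on $\SL_n(\RR)$ and by an inner automorphism on $\SU(2)$.

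Let $c$ be a continuous bounded class of norm at most one on $G\times\SL_n(\CC)^r$. Its image in $H^3_c$ is $\sum a_i\beta_i$, where $\beta_i$ runs over the Borel classes of the complex factors. Map $\SL_n(\CC)$ to the $i$-th complex factor by the identity if $a_i\ge0$ and by $\kappa$ otherwise, and trivially to any other factor. The pull-back of $c$ represents $(\sum|a_i|)\beta$, so $b_n\sum|a_i|\le1$. Hence
\[
\langle\iota_{\boldsymbol\sigma}^*c,\alpha\rangle\le\frac1{b_n}\max_\sigma|\beta_\sigma(\alpha)|.
\]
Together with Theorem \ref{thm:main}, this proves the formula for $\|\alpha\|$.

Every admissible locally constant function arises from some $\alpha$. Indeed, such a function factors through $\Gal(k'/\QQ)$ for a finite Galois extension $k'$ containing $i$. It amounts to a choice of one real number for each complex place of $k=k'\cap F$. By \eqref{eq:BY}, the Borel classes of these places are linearly independent on $H_3(\GG(k))$, so any choice is realized.

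Therefore $H_3(G^\delta)$ modulo null classes is isomorphic to the space of admissible locally constant functions, and the Gromov norm corresponds to $b_n^{-1}$ times the supremum norm. This space is dense in the space of admissible continuous functions. By Proposition \ref{prop:standard}(i) the bounded classes form its dual, and the Riesz representation theorem identifies that dual with the admissible measures, with the stated norm.
\end{proof}

We record two consequences. The first is the rigidity conjecture modulo null classes.

\begin{theorem}[Rigidity]\label{thm:rigid}
Let $G$ be as in Theorem \ref{thm:three}. The map $H_3(G_{\mathrm{alg}})\to H_3(G^\delta)$ is injective, and its image is a complement to the subspace of null classes. In particular, the rigidity conjecture $H_3(\SL_2(\Qbar);\QQ)=H_3(\SL_2(\CC)^\delta;\QQ)$ holds if and only if the Gromov seminorm on $H_3(\SL_2(\CC)^\delta;\RR)$ is a norm.
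\end{theorem}
\begin{proof}
The two subspaces span by Corollary \ref{cor:alg}. If a class in $H_3(\GG(k))$ becomes null in $H_3(G^\delta)$, then every $\beta_\sigma$ vanishes on it, so it is zero by \eqref{eq:BY}.
\end{proof}

The second concerns the Bloch group $\mathcal B(\CC)$. Recall that the pre-Bloch group is generated by symbols $[z]$, $z\in\CC\setminus\{0,1\}$, subject to the five-term relation, and that $\mathcal B(\CC)$ is the kernel of $[z]\mapsto z\wedge(1-z)$. Let $D$ be the Bloch--Wigner dilogarithm, so that $D(z)$ is the signed volume of the ideal tetrahedron with cross-ratio $z$.

\begin{corollary}
For every $\zeta\in\mathcal B(\CC)\otimes\QQ$,
\[
\inf\Big\{\sum|q_i| : \zeta=\sum q_i[z_i],\ q_i\in\QQ\Big\}=\frac1{v_3}\max_{\sigma\in\Aut(\CC)}|D(\sigma\zeta)|.
\]
\end{corollary}
\begin{proof}
The left side is at least the right side because $|D|\le v_3$. For the other inequality we use the Bloch--Wigner isomorphism $H_3(\SL_2(\CC)^\delta;\QQ)\cong\mathcal B(\CC)\otimes\QQ$; see \cite{Du01}. It sends a simplex $(g_0,\dots,g_3)$ to the symbol of the cross-ratio of the points $g_i\infty$, or to zero if these are not distinct. It commutes with $\Aut(\CC)$, and under it $\beta$ corresponds to $\pm D$. The seminorm of a rational class can be computed with rational cycles. So the left side is at most the Gromov seminorm of the class corresponding to $\zeta$, which equals the right side by Theorem \ref{thm:three}.
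\end{proof}

\begin{remark}
Since $\SO(3)$ is the quotient of $\SU(2)$ by a finite central subgroup, the two discrete groups have the same real homology and bounded cohomology. Thus $H^2_b(\SO(3)^\delta)=0$, whereas the bounded classes in $H^3(\SO(3)^\delta)$ form an infinite dimensional space of measures.
\end{remark}

\end{document}
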